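\documentclass[oneside,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title[A systolic inequality for monodromy]{A systolic inequality for the monodromy\\ of variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

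\begin{abstract}
The classical bounds for the monodromy of a variation of Hodge structure on a curve deteriorate as the number of singular points grows. We prove a systolic inequality in which neither this number nor the genus appears. On a curve of gonality $\gamma$, every non-constant polarized variation of rank $r$ has monodromy operators of Hodge norm at most $(2\gamma)^{cr^5}$ that generate a non-amenable group. For integral variations this produces an operator whose spectral radius exceeds $1$ and is polynomially bounded in $\gamma$. The same holds for dilatations in families of curves. The polynomial order of growth is optimal. The proofs rest on an isoperimetric property of arbitrary conformal metrics on branched covers of the sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we consider the following problem. How small an element of exponential growth must the monodromy group of a non-constant algebraic family contain? We determine the order of magnitude of the answer in terms of the gonality of the base, for variations of Hodge structure of any type and for families of curves. No assumption is made on the degenerate fibers.

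\subsection{Short loops and gonality}
A closed hyperbolic surface of genus $g$ has a closed geodesic of length $O(\log g)$, and congruence surfaces show that this order is sharp \cite{BS}. Hwang--To \cite{HT2} bounded the injectivity radius of such a surface in terms of its gonality. These results do not apply directly to the period map of a variation on a punctured curve. The metric it induces can have cusps, long necks and cone points, and a short loop may well have trivial or unipotent monodromy.

The usual way to bound monodromy is the Schwarz lemma, as in Deligne's finiteness theorem \cite{Del}. It compares the Hodge metric with the Poincar\'e metric of the punctured curve, so the outcome depends on the punctures. Our main result is free of this dependence.

\begin{thmintro}\label{thmA}
There is an absolute constant $c$ with the following property. Let $\VV$ be a polarized complex variation of Hodge structure of rank $r$ on a curve $U$ of gonality $\gamma$, with non-constant period map. Then there are a point $x\in U$ and finitely many loops based at $x$ whose monodromy operators $T_1,\ldots,T_k$ generate a non-amenable group and satisfy
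\[
\|T_i^{\pm1}\|_x\le (2\gamma)^{cr^5}.
\]
Here $\|\cdot\|_x$ is the operator norm for the Hodge metric at $x$.
\end{thmintro}

The monodromy group need not be discrete, and the local monodromies need not be quasi-unipotent.

\subsection{Integral variations}
When the monodromy preserves a lattice, Theorem \ref{thmA} has consequences that no longer refer to the Hodge metric. Recall that a group \emph{satisfies the law} $w$, for a non-trivial word $w$ in a free group, if all the values of $w$ on the group are trivial.

\begin{thmintro}\label{thmB}
Let $\VV$ be an integral variation of rank $r$ with infinite monodromy, on a curve of gonality $\gamma$.
\begin{enumerate}[(i)]
\item Some monodromy operator has spectral radius $\lambda$ with
\[
1+1/r\le\lambda\le(2\gamma)^{c(r)}.
\]
\item If the monodromy group of $\VV/N\VV$ satisfies a law $w$, then $N\le(2\gamma)^{c(r,w)}$.
\end{enumerate}
\end{thmintro}

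By (i), for given $r$ and $\gamma$ there is a finite list of integral polynomials, each with a root outside the unit circle, such that every infinite monodromy group realizes one of them as a characteristic polynomial. Modular curves show that the upper bound cannot be replaced by $\gamma^{o(1)}$, see \S\ref{subsec:sharp}.

Part (i) can also be read as a lower bound for the gonality. For an integral variation on a smooth variety, let $\sys(\VV)$ be the infimum of $\log\lambda$ over the spectral radii $\lambda>1$ of its monodromy operators. This quantity ignores cusps and torsion.

\begin{corintro}
Let $\VV$ be an integral variation of rank $r$ on a smooth complex algebraic variety $X$. Every curve mapping to $X$ on which the period map is non-constant has gonality at least $\frac12\exp(\sys(\VV)/c(r))$.
\end{corintro}

Lower bounds for the genus and the gonality have mostly been sought for congruence covers. Abramovich \cite{Abr} and Ellenberg--Hall--Kowalski \cite{EHK} combine the Li--Yau inequality \cite{LY} with a spectral gap, for covers of a fixed curve. Brunebarbe \cite{Bru} treats all curves in the congruence covers of a fixed variety carrying a variation. Bounds that are uniform in the family go back to Nadel \cite{Nad} and Hwang--To \cite{HT1} for abelian varieties with full level structure. In Theorem \ref{thmB} the variation is arbitrary, no spectral gap is used, and (i) involves no congruence condition.

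There is a limit to what we prove. The operators in Theorem \ref{thmA} are not shown to generate a Zariski dense subgroup of the monodromy group. In particular we do not bound the order of a single torsion section, which Looper--Yap \cite{LoY} have done for abelian varieties by other means.

\subsection{Families of curves}
For a mapping class $\varphi$, let $\lambda(\varphi)$ be the exponential of its translation length for the Teichm\"uller metric. Thus $\lambda(\varphi)>1$ exactly when $\varphi$ has a pseudo-Anosov component. Shiga \cite{Shi} showed that the monodromy of a non-isotrivial family of curves is irreducible, so that it contains such classes. We bound one of them uniformly.

\begin{thmintro}\label{thmC}
The monodromy group of a non-isotrivial smooth projective family of curves of genus $g\ge2$, over a curve of gonality $\gamma$, contains a mapping class $\varphi$ with
\[
1<\lambda(\varphi)\le(2\gamma)^{c(g)}.
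\]
\end{thmintro}

\subsection{Conformal metrics}
The gonality enters through the following statement, which requires neither completeness nor a curvature bound. The norm $\|\cdot\|_\omega$ is the $L^1$ norm, see \S\ref{subsec:notations}.

\begin{thmintro}\label{thmD}
There is an absolute constant $c_0$ with the following property. Let $\omega$ be a conformal pseudo-metric of finite non-zero area on a curve $U$ of gonality $\gamma$, and let $0<\varepsilon\le1$. Then there is a compactly supported Lipschitz function $f\ge0$ on $U$ such that
\[
\|df\|_\omega<\varepsilon\int_U f\,\omega,
\]
and whose support lies in an open ball for $\omega$ of radius $c_0\,\varepsilon^{-1}\log(2\gamma/\varepsilon)$.
\end{thmintro}

We confront it with a linear isoperimetric inequality, valid on any open set whose monodromy is amenable. The latter comes from bounded primitives, in the spirit of Gromov's K\"ahler hyperbolicity \cite{Gro}.

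The proof of Theorem \ref{thmD} draws on two sources. We localize on a smallest disc of prescribed area, as in Brody's lemma and in Korevaar's eigenvalue estimates \cite{Kor}. We then adapt the technique of padded decompositions of graphs. Slicing along a distance function comes from Klein--Plotkin--Rao \cite{KPR}, exponential radii from Linial--Saks \cite{LS} and Bartal \cite{Bar}, and the ordering of centers along a tree from Filtser \emph{et al.}\ \cite{Fil}. The argument given here is self-contained.

\subsection{Notations and conventions}\label{subsec:notations}
A \emph{curve} $U$ is the complement of a finite set in a compact connected Riemann surface. Its \emph{gonality} is the least degree of a non-constant map from this surface to $\PP^1$. Its universal cover is denoted by $\widetilde U$.

A \emph{conformal pseudo-metric} is a $2$-form locally written as $\omega=\rho^2\,dx\wedge dy$, where $z=x+iy$ is a holomorphic coordinate and $\rho\ge0$ is continuous. It defines a measure, a length element $\rho|dz|$ and a pseudo-distance $\dist_\omega$. For a real $1$-form $\alpha$, with Euclidean norm $|\alpha|$ in the coordinate $z$, we put
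\[
\|\alpha\|_\omega=\int|\alpha|\,\rho\,dx\,dy .
\]
The notation $|\alpha|_\omega\le b$ means that $|\alpha|\le b\rho$ almost everywhere. Both notions are independent of the coordinate. By the Cauchy--Schwarz inequality, $\|df\|_\omega^2$ is at most the Dirichlet integral of $f$ times the area of the support of $df$. Lipschitz conditions are understood in local coordinates.

An \emph{integral variation} is a local system of free $\ZZ$-modules of finite rank whose complexification underlies a polarized complex variation of Hodge structure. Amenability refers to discrete groups. We use it through the fixed point property for continuous affine actions on compact convex sets. Finally, $a\lesssim b$ means that $a\le cb$ for an absolute constant $c$.

\section{Conformal metrics on branched covers}

In this section we prove Theorem \ref{thmD}. We first find a disc in the projective line, of controlled area, which carries a slowly varying function. We then split the pull-back of this function into pieces of small diameter, at a small cost in total variation.

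\subsection{Localization on the line}
Fix a map $\pi$ of degree $\gamma$ from the compactification of $U$ to $\PP^1$. Removing points from $U$ preserves areas and does not decrease distances. We may therefore assume that $\pi\colon U\to B$ is an unramified covering of the complement $B$ of a finite subset of $\PP^1$.

Let $m=\pi_*\omega$. It is a conformal pseudo-metric on $B$ with the same total area as $\omega$. The Cauchy--Schwarz inequality over the $\gamma$ sheets gives
\begin{equation}\label{eq:sheets}
\|\pi^*\alpha\|_\omega\le\sqrt\gamma\,\|\alpha\|_m
\end{equation}
for any $1$-form $\alpha$ on $B$. We choose a smooth complete conformal metric $\nu\ge m$ on $B$ such that
\[
\nu(B)-m(B)\le\min\{1,m(B)\}.
\]
To obtain it, approximate $m$ from above and add a small multiple of a complete metric of finite area. Notice that $\omega\le\pi^*\nu$. Throughout the section we put
\[
A=\gamma/\varepsilon^2\ge1.
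\]

\begin{lemma}\label{lem:disc}
There are an open round disc $\Omega_0\subset\PP^1$ with boundary in $B$, and a Lipschitz function $\eta\colon\PP^1\to[0,1]$ with compact support in $\Omega_0$, such that the number $M=\int\eta\,m$ is positive and
\[
\nu(\Omega_0)\lesssim M\lesssim A,\qquad
\operatorname{length}_\nu(\partial\Omega_0)\lesssim A,\qquad
\sqrt\gamma\,\|d\eta\|_m\lesssim\varepsilon M.
\]
\end{lemma}

\begin{proof}
We measure radii in the round metric of the unit sphere. Suppose first that some disc of radius at most $1/10$ has $m$-area at least $A$. As $m$ has no atoms, there is such a disc $D_t$ of least radius $t>0$. Write $D_s$ for the concentric disc of radius $s$. The disc $D_{3t}$ is covered by a bounded number of discs of radius $t/2$, so that $\nu(D_{3t})\lesssim A$.

Let $\eta$ be $1$ on $D_t$, $0$ outside $D_{2t}$, and affine in the radius in between. Then $A\le M\lesssim A$. The Dirichlet integral of $\eta$ is bounded, and hence
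\[
\sqrt\gamma\,\|d\eta\|_m\lesssim\sqrt{\gamma A}=\varepsilon A.
\]
The Cauchy--Schwarz inequality also gives $\int_{2t}^{3t}\operatorname{length}_\nu(\partial D_s)\,ds\lesssim t\sqrt A$. We can thus take $\Omega_0=D_s$ for a suitable $s\in(2t,3t)$.

If there is no such disc, then $m(B)\lesssim A$. Fix $o\in B$. A logarithmic cut-off function $\eta$ vanishing near $o$ can be chosen with $M\ge m(B)/2$ and with arbitrarily small Dirichlet integral. We take for $\Omega_0$ the complement of a sufficiently small closed disc around $o$, and conclude since $\nu(B)\le2m(B)$.
\end{proof}

\subsection{A tree of discs}
Let $u$ be the $\nu$-distance to $\partial\Omega_0$, as a function on $\overline\Omega_0\cap B$. It is proper, because $\nu$ is complete. Its sublevel sets are connected, because $\partial\Omega_0$ is.

Choose a smooth function $u'$ with $|u'-u|<1/4$ and $|du'|_\nu\le2$. By the coarea formula, for each integer $k\ge1$ there is a regular value $t_k\in(k+1/4,k+3/4)$ of $u'$ whose level set has length $\lesssim A$. Let $K_k$ be the component of $\{u'\le t_k\}$ containing $\partial\Omega_0$. Then
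\begin{equation}\label{eq:K}
\{u\le k\}\subset K_k\subset\{u<k+1\}.
\end{equation}
We call the components of $\Omega_0\setminus K_k$ the \emph{cells of generation $k$}, and we regard $\Omega_0$ as the only cell of generation $0$. There are finitely many cells in each generation. Since $K_k\cup(\PP^1\setminus\Omega_0)$ is a connected compact subsurface of the sphere, every cell is bounded by a single closed curve. This curve lies in $B$ and has length $\lesssim A$.

For each cell $\Omega$, choose $\lesssim A$ points that cut $\partial\Omega$ into arcs of length at most $1$. Let $Z_\Omega\subset U$ be their full preimage, so that
\begin{equation}\label{eq:Z}
\#Z_\Omega\lesssim\gamma A.
\end{equation}

\begin{lemma}\label{lem:cells}
Let $x\in\pi^{-1}(\Omega_0)$ and $y=\pi(x)$. Among the cells containing $y$ there is one of largest generation, say $\Omega$ of generation $k$. It satisfies
\[
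u(y)-2<k\le u(y)\qquad\text{and}\qquad\dist_\omega(x,Z_\Omega)\le3.
\]
\end{lemma}

\begin{proof}
The existence of $\Omega$ and the bounds on $k$ follow from \eqref{eq:K}. A shortest path from $y$ to $\partial\Omega_0$ meets $\partial\Omega$, on which $u\ge k$. It does so after a length less than $2$. We continue along $\partial\Omega$ to one of the chosen points, and lift the resulting path starting from $x$. The lift has length at most $3$, as $\omega\le\pi^*\nu$.
\end{proof}

\subsection{A partition of unity}
Put $n=\lceil A\rceil$. For $j\ge0$, define functions on $\Omega_0\cap B$ by
\[
\psi_j=\max\{0,\,1-|u/n-j|\}.
\]
Their sum is $1$, and $\sum_j|d\psi_j|_\nu\le2/n$. Since $m\le\nu$, we deduce from \eqref{eq:sheets} and Lemma \ref{lem:disc} that
\begin{equation}\label{eq:slabs}
\sum_j\|d(\psi_j\circ\pi)\|_\omega\le\frac{2\sqrt\gamma}{n}\,\nu(\Omega_0)\lesssim\varepsilon M.
\end{equation}
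Let $G_j\subset\pi^{-1}(\Omega_0)$ be the open set where $\psi_j\circ\pi>0$. We have no control on the number of unit balls needed to cover $G_j$. The next lemma gets around this by using, at each point, only the centers attached to the cells that contain its image.

\begin{lemma}\label{lem:partition}
On each $G_j$ there is a finite family of locally Lipschitz functions $\chi_\zeta\ge0$ such that
\[
\sum_\zeta\chi_\zeta=1,\qquad\sum_\zeta|d\chi_\zeta|_\omega\le4\varepsilon,
\]
and each $\chi_\zeta$ vanishes outside a ball of $U$ of radius $\lesssim\varepsilon^{-1}\log(2\gamma/\varepsilon)$.
\end{lemma}

\begin{proof}
The indices are the pairs $\zeta=(\Omega,z)$, where $z\in Z_\Omega$ and the generation $k$ of $\Omega$ satisfies
\[
(j-1)n-2<k<(j+1)n.
\]
This range contains the generation provided by Lemma \ref{lem:cells} for every $x\in G_j$. Order the indices totally, in such a way that lower generations come first. A point lies in at most one cell of each generation. By \eqref{eq:Z}, there is thus an integer $1\le\tau\lesssim\gamma A^2$ such that, for any $x$, at most $\tau$ indices satisfy $\pi(x)\in\Omega$.

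Consider the function
\[
\phi(t)=\min\Bigl\{1,\ \max\bigl\{0,\ (1+\tau^{-1})e^{-\varepsilon(t-4)}-\tau^{-1}\bigr\}\Bigr\}.
\]
It equals $1$ for $t\le4$, vanishes for $t\ge4+\varepsilon^{-1}\log(1+\tau)$, and satisfies $|\phi'|\le\varepsilon(\phi+\tau^{-1})$. For $\zeta=(\Omega,z)$ and $x\in G_j$, set
\[
p_\zeta(x)=\mathbf 1_\Omega(\pi(x))\,\phi(\dist_\omega(z,x)),\qquad
q_\zeta=\prod_{\zeta'<\zeta}(1-p_{\zeta'}),\qquad
\chi_\zeta=p_\zeta q_\zeta .
\]
The assertion on supports is clear. By Lemma \ref{lem:cells}, at each point some $p_\zeta$ equals $1$. Hence
\[
\sum_\zeta\chi_\zeta=1-\prod_\zeta(1-p_\zeta)=1.
\]

The function $p_\zeta$ may jump over $\partial\Omega$, and we claim that this does not affect the $\chi_\zeta$. Let $x\in G_j$, and let $k$ be the generation given by Lemma \ref{lem:cells}. There is an index $\zeta_0$ of generation $k$ with $p_{\zeta_0}=1$ near $x$. Therefore $\chi_\zeta=0$ near $x$ for all indices of generation greater than $k$. On the other hand, $\pi(x)$ lies in a cell of each generation up to $k$, hence on the boundary of none of the cells of these generations. The corresponding $p_\zeta$ are Lipschitz near $x$, and the claim follows.

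It remains to estimate the differentials, which we can do away from the preimages of the boundaries of the cells. Expand them by the Leibniz rule. The form $dp_\zeta$ occurs in $d\chi_\zeta$ with coefficient $q_\zeta$. For $\zeta''>\zeta$, it occurs in $d\chi_{\zeta''}$ with coefficient
\[
-q_\zeta\,p_{\zeta''}\prod_{\zeta<\zeta'<\zeta''}(1-p_{\zeta'}),
\]
and the absolute values of these coefficients add up to at most $q_\zeta$. Consequently, at a point $x$,
\[
\sum_\zeta|d\chi_\zeta|_\omega\le2\sum_\zeta q_\zeta|dp_\zeta|_\omega
\le2\varepsilon\sum_{\zeta\colon\pi(x)\in\Omega}q_\zeta\,(p_\zeta+\tau^{-1})\le4\varepsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Write $\chi_{j,\zeta}$ for the functions just constructed on $G_j$, and put
\[
f_{j,\zeta}=((\eta\psi_j)\circ\pi)\cdot\chi_{j,\zeta}.
\]
Extended by zero, these are compactly supported Lipschitz functions on $U$, with sum $\eta\circ\pi$. By \eqref{eq:sheets}, \eqref{eq:slabs} and Lemmas \ref{lem:disc} and \ref{lem:partition}, there is an absolute constant $c_1\ge1$ such that
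\[
\sum_{j,\zeta}\|df_{j,\zeta}\|_\omega<c_1\varepsilon M=c_1\varepsilon\sum_{j,\zeta}\int_U f_{j,\zeta}\,\omega.
\]
One of the functions therefore satisfies $\|df\|_\omega<c_1\varepsilon\int f\omega$. The theorem follows upon replacing $\varepsilon$ by $\varepsilon/c_1$.
\end{proof}

\section{Bounded primitives and short loops}

In this section we turn Theorem \ref{thmD} into a criterion for the existence of short loops with non-amenable monodromy. We then check the criterion for variations of Hodge structure, by differentiating determinants of the Hodge metric.

\subsection{A criterion}

\begin{proposition}\label{prop:criterion}
Let $\omega$ be a conformal pseudo-metric of finite non-zero area on a curve $U$ of gonality $\gamma$. Let $\varrho\colon\pi_1(U)\to G$ be a group homomorphism, and let $b\ge1$. Suppose that for every subgroup $\Pi\subset\pi_1(U)$ with amenable image there is a $\Pi$-invariant measurable $1$-form $\beta$ on $\widetilde U$ such that
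\[
|\beta|_\omega\le b\qquad\text{and}\qquad d\beta\ge\omega\quad\text{as currents}.
\]
Then there are finitely many loops with a common base point, of length $\lesssim b\log(2b\gamma)$, whose images generate a non-amenable subgroup of $G$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thmD} with $\varepsilon=1/b$. We obtain a function $f$ supported in an open ball $O$, with center $x$ and radius $R=c_0b\log(2b\gamma)$. Each point of $O$ is joined to $x$ within $O$ by a path of length less than $R$. Cutting a loop into arcs of length at most $1$, we see that $\pi_1(O,x)$ is generated by loops of length at most $2R+1$.

Let $\Pi$ be the image of $\pi_1(O,x)$ in $\pi_1(U,x)$. It is the stabilizer of a component of the preimage of $O$ in $\widetilde U$. If $\varrho(\Pi)$ were amenable, the form $\beta$ would descend to $O$, and we would find
\[
\int_O f\,\omega\le\int_O\beta\wedge df\le b\,\|df\|_\omega<\int_O f\,\omega .
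\]
Hence $\varrho(\Pi)$ is not amenable. Since an increasing union of amenable groups is amenable, finitely many of the loops suffice.
\end{proof}

\subsection{Determinants of the Hodge metric}
Let $\VV$ be a polarized complex variation of rank $r$ on $U$. Its flat connection decomposes as
\[
\nabla=D+\theta+\theta^*.
\]
Here $D$ preserves the Hodge metric, and the Higgs field $\theta$ is nilpotent and satisfies $D^{0,1}\theta=0$. In a local coordinate we write $\theta=\Theta\,dz$, and we set
\[
\omega=4|\Theta|^2\,dx\wedge dy,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. This pseudo-metric vanishes identically if and only if the period map is constant. By the Schwarz lemma for period maps \cite{GS}, near each puncture it is bounded by a multiple of the Poincar\'e metric of the punctured disc. Its area is therefore finite.

A flat section $v$ satisfies
\begin{equation}\label{eq:flat}
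D_zv=-\Theta v,\qquad D_{\bar z}v=-\Theta^*v.
\end{equation}
In particular, parallel transport along a path of length $L$ for $\omega$ has norm at most $e^L$.

\begin{lemma}\label{lem:nilpotent}
Let $\Theta$ be a nilpotent complex matrix of size $r$, and let $\Theta'$ be obtained from it by erasing the diagonal. Then $|\Theta|^2\le4r^3|\Theta'|^2$.
\end{lemma}

\begin{proof}
For $0\le t\le1$, the eigenvalues of $(\Theta-\Theta')+t\Theta'$ lie in the union of the closed discs of radius $|\Theta'|$ centered at the entries $\Theta_{ii}$. By continuity in $t$, each component of this union contains an eigenvalue of $\Theta$. The union is thus connected and contains $0$. It follows that $|\Theta_{ii}|\le(2r-1)|\Theta'|$, and we conclude since $1+r(2r-1)^2\le4r^3$.
\end{proof}

Let $V$ be the space of flat sections on $\widetilde U$. Given a complete flag $\xi$ in $V$, choose an adapted basis $v_1,\ldots,v_r$ and define
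\[
h_\xi=\sum_{k=1}^{r-1}\log|v_1\wedge\cdots\wedge v_k|^2 .
\]
This is a smooth function on $\widetilde U$. The choice of basis only affects it by an additive constant.

\begin{lemma}\label{lem:busemann}
The form $\beta_\xi=2r^3\star dh_\xi$ satisfies $|\beta_\xi|_\omega\le4r^{9/2}$ and $d\beta_\xi\ge\omega$.
\end{lemma}

\begin{proof}
From \eqref{eq:flat} and $D_{\bar z}\Theta=0$ we obtain, for any flat section $v$,
\[
\partial_z|v|^2=-2\langle\Theta v,v\rangle,\qquad
\partial_{\bar z}\partial_z|v|^2=2|\Theta v|^2+2|\Theta^*v|^2 .
\]
At a point where $|v|=1$, the quantity $\partial_{\bar z}\partial_z\log|v|^2$ is thus twice the sum of the squared norms of the components of $\Theta v$ and $\Theta^*v$ orthogonal to $v$.

We apply this to $v_1\wedge\cdots\wedge v_k$, in the variation $\bigwedge^k\VV$. We may assume that the basis is orthonormal at the point under consideration. Summing over $k$, we find at that point
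\[
\partial_zh_\xi=-2\sum_i(r-i)\,\Theta_{ii},\qquad
\partial_{\bar z}\partial_zh_\xi=2\sum_{i,j}|i-j|\,|\Theta_{ij}|^2 .
\]
The first identity gives $|dh_\xi|=2|\partial_zh_\xi|\le4r^{3/2}|\Theta|$. The second one, combined with Lemma \ref{lem:nilpotent}, gives
\[
d\star dh_\xi=4\,\partial_{\bar z}\partial_zh_\xi\,dx\wedge dy\ge2r^{-3}|\Theta|^2\,dx\wedge dy.
\]
These are the required inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The fundamental group acts on $\widetilde U$ and on $V$, and $g^*\beta_{g\xi}=\beta_\xi$ for all $g$. A subgroup $\Pi$ with amenable image in $\GL(V)$ preserves a probability measure $\mu$ on the variety of complete flags. The average
\[
\beta=\int\beta_\xi\,d\mu(\xi)
\]
is then $\Pi$-invariant, and it satisfies the inequalities of Lemma \ref{lem:busemann}. Proposition \ref{prop:criterion} applies with $b=4r^{9/2}$. The loops it provides have length $\lesssim r^5\log(2\gamma)$, and the bound on parallel transport completes the proof.
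\end{proof}

\section{Integral variations}

In this section we prove Theorem \ref{thmB}. The lattice may be very degenerate for the Hodge metric at the base point, so a bound on Hodge norms does not bound matrix entries. We work with traces instead. The first part of the next lemma is a variant of an argument of Burnside. The second is an instance of the escape from subvarieties used by Eskin--Mozes--Oh \cite{EMO}.

\begin{lemma}\label{lem:words}
Let $\Sigma\subset\GL_r(\ZZ)$ be a finite set, stable under inversion and containing $1$, which generates a non-amenable group $\Gamma$.
\begin{enumerate}[(i)]
\item For some $\ell$ depending only on $r$, there is $g\in\Sigma^\ell$ with $|\tr g|\ge r+1$.
\item Let $w$ be a non-trivial word in $k$ letters. For some $\ell$ depending only on $r$ and $w$, there are $g_0,\ldots,g_k\in\Sigma^\ell$ such that
\[
F(g_0,\ldots,g_k):=\tr\bigl(g_0\,(w(g_1,\ldots,g_k)-1)\bigr)\ne0.
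\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be the $\QQ$-span of $\Gamma$ in the matrix algebra. Its radical $\mathfrak r$ is the kernel of the form $(a,a')\mapsto\tr(aa')$ on $\mathfrak A$. Let $\overline\Gamma$ be the image of $\Gamma$ in $(\mathfrak A/\mathfrak r)^\times$. The kernel of $\Gamma\to\overline\Gamma$ is nilpotent, so $\overline\Gamma$ is not amenable.

The spans of the sets $\Sigma^j$ increase strictly until they reach $\mathfrak A$. Hence $\mathfrak A$ has a basis $(e_i)$ contained in $\Sigma^{r^2}$. Put $K=(2r+1)^{r^2}$. As $\overline\Gamma$ is infinite, the image of $\Sigma^K$ in it has more than $K$ elements. They give pairwise distinct integer vectors $(\tr(ge_i))_i$, which cannot all have their entries in $[-r,r]$. This proves (i), with $\ell=K+r^2$.

By the Tits alternative \cite{Tit}, a finitely generated linear group that is not virtually solvable contains a non-abelian free group. Thus $\overline\Gamma$ satisfies no law, and $F$ does not vanish identically on $\Gamma^{k+1}$. Let $P$ be the space of polynomial functions of degree at most $|w|+1$ in the entries of $g_0^{\pm1},\ldots,g_k^{\pm1}$. It contains $F$ and is stable under left translations. The subspace of $P^\vee$ spanned by the evaluations at the points of $(\Sigma^j)^{k+1}$ increases strictly with $j$ until it is $\Gamma^{k+1}$-stable. At that stage it contains the evaluations at all the points of $\Gamma^{k+1}$. This proves (ii), with $\ell=\dim P$.
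\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If the period map were constant, the monodromy would preserve both a lattice and a positive definite metric, and so be finite. Theorem \ref{thmA} therefore applies. We take for $\Sigma$ the set consisting of $1$ and the $T_i^{\pm1}$. The elements of $\Sigma^\ell$ have Hodge norm at most $(2\gamma)^{cr^5\ell}$. Assertion (i) now follows from Lemma \ref{lem:words}(i).

Under the hypothesis of (ii), all the values of $F$ are integers divisible by $N$. Lemma \ref{lem:words}(ii) gives a non-zero one, whence
\[
N\le2r\,(2\gamma)^{cr^5\ell(|w|+1)}.\qedhere
\]
\end{proof}

The corollary of the introduction follows by pulling back $\VV$ to the curve. The monodromy there is infinite, by Theorem \ref{thmA}.

\section{Special geometries}

In this section we apply Proposition \ref{prop:criterion} to maps into K\"ahler hyperbolic spaces, and deduce Theorem \ref{thmC}. We end with the example showing that our bounds have the correct order.

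\subsection{K\"ahler hyperbolic targets}

\begin{proposition}\label{prop:kahler}
Let $Y$ be a K\"ahler manifold whose K\"ahler form has a primitive of norm at most $b\ge1$. Let $G$ be a group acting on $Y$ by holomorphic isometries, and let $U$ be a curve of gonality $\gamma$. Let $\Phi\colon\widetilde U\to Y$ be a non-constant holomorphic map, equivariant for $\varrho\colon\pi_1(U)\to G$, such that the induced pseudo-metric $\omega$ on $U$ has finite area. Then there are a point $y\in Y$ and finitely many elements of $\varrho(\pi_1(U))$ that move $y$ by $\lesssim b\log(2b\gamma)$ and generate a non-amenable group.
\end{proposition}

\begin{proof}
Consider the measurable $1$-forms $\beta$ on $\widetilde U$ that are invariant under $\ker\varrho$ and satisfy $|\beta|_\omega\le b$ and $d\beta=\omega$. They form a convex set, compact for the weak topology of currents. It is not empty, since it contains the pull-back of the given primitive. The group $\varrho(\pi_1(U))$ acts on this set, and each amenable subgroup has a fixed point. We conclude by Proposition \ref{prop:criterion}.
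\end{proof}

\begin{remark}
The proposition applies to any bounded symmetric domain, with any group of automorphisms. The finiteness of the area then follows from the Schwarz lemma.
\end{remark}

\subsection{Moduli of curves}

\begin{proof}[Proof of Theorem \ref{thmC}]
After removing points, we may assume that the base $U$ is hyperbolic. The family defines a non-constant holomorphic map from $\widetilde U$ to Teichm\"uller space, equivariant for the monodromy. By Royden's theorem \cite{Roy}, the Teichm\"uller metric is the Kobayashi metric. Its pull-back is thus dominated by the Poincar\'e metric of $U$, and has finite area.

By McMullen \cite[Thm.~1.1]{McM}, Teichm\"uller space carries a K\"ahler metric that is invariant under the mapping class group, is comparable to the Teichm\"uller metric, and whose K\"ahler form has a bounded primitive. Proposition \ref{prop:kahler} yields a finite set $\Sigma$ of monodromy elements that generates a non-amenable group $\Gamma$. Each of them moves a certain point by a Teichm\"uller distance at most $c'(g)\log(2\gamma)$.

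A subgroup of the mapping class group in which no element has a pseudo-Anosov component is virtually abelian \cite{Iva}. Hence some element of $\Gamma$ has such a component. By a theorem of Mangahas \cite{Man}, there is a word $\varphi$ in $\Sigma$, of length bounded in terms of $g$, whose active subsurface contains that of every element of $\Gamma$. Here the active subsurface is the union of the pseudo-Anosov components and the twisted annuli of a pure power. It follows that $\varphi$ has a pseudo-Anosov component, so $\lambda(\varphi)>1$. The upper bound results from the triangle inequality.
\end{proof}

\subsection{Optimality}\label{subsec:sharp}
For $N\ge3$, consider the first cohomology of the universal elliptic curve with full level $N$ structure, over a connected component of the modular curve. The base has gonality $\gamma\le N^3$, and the monodromy group is $\Gamma(N)\subset\mathrm{SL}_2(\ZZ)$. Every $T\in\Gamma(N)$ satisfies
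\[
2-\tr T=\det(T-1)\equiv0\pmod{N^2}.
\]
A spectral radius $\lambda>1$ therefore satisfies $\lambda\ge N^2-3\ge\gamma^{2/3}-3$. Moreover $\gamma$ tends to infinity with $N$, by Theorem \ref{thmB}. Hence no bound $\gamma^{o(1)}$ can hold in Theorem \ref{thmB}(i). The same is then true of Theorem \ref{thmA}, and the logarithm of $\gamma$ in Theorem \ref{thmD} cannot be replaced by a function of smaller order.

\begin{remark}
\begin{enumerate}[(i)]
\item We do not expect the exponent $cr^5$ in Theorem \ref{thmA} to be optimal.
\item Theorem \ref{thmB} fails for arbitrary irreducible local systems. The fundamental group of $\PP^1\setminus\{0,1,\infty\}$ is free, so it embeds in $\Gamma(N)$ for every $N$.
\end{enumerate}
\end{remark}

\end{document}
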